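\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Critical Robin Problems]{Positive Solutions for Critical Robin Problems in Bounded and Exterior Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $-\Delta u=u^{(n+2)/(n-2)}$ with the Robin condition $\partial_\nu u+\beta u=0$ has a positive solution in every smooth bounded domain and for every $\beta>0$. There are infinitely many as soon as $\beta$ exceeds $(n-2)/2$ times the mean curvature at one boundary point, and in every exterior domain. The proof is a linking argument for many boundary bubbles, with constraints on their masses and barycenters.
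\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a smooth bounded domain of $\R^n$, $n\ge3$, with outward normal $\nu$, and let $p=2n/(n-2)$. We study the problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u=u^{p-1},\quad u>0&\text{in }\Omega,\\
\partial_\nu u+\beta u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\beta$ is a smooth function, the model case being that of a positive constant. The two limiting problems are obstructed. For $\beta=0$ there is no solution, as one sees by integrating the equation. For the Dirichlet condition there is none in star-shaped domains, by Pohozaev's identity, whereas Bahri and Coron \cite{BC} found one when $\Omega$ has non-trivial homology with coefficients in $\mathbb Z_2$.

The known results for \eqref{P} depend on the mean curvature $H$ of $\partial\Omega$, which we normalize so that $H=1$ for the unit ball. If $\beta<\frac{n-2}2H$ at some point, the associated Sobolev quotient has a minimizer, by the work of X.-J.~Wang \cite{W} and Adimurthi and Mancini \cite{AM}; see also \cite{CGL}. If $\beta\equiv\frac{n-2}2H$, then \eqref{P} is the Yamabe problem with minimal boundary, which Escobar \cite{E} solved for all Euclidean domains. For large $\beta$, on the other hand, the sharp inequality of Li and Zhu \cite{LZ} shows that there is no minimizer. Radial symmetry does not help: in the unit ball a radial solution exists only if $\beta<n-2$ (see \cite{W,LX}). To our knowledge, it has remained open whether \eqref{P} is solvable in a general domain beyond the range covered by minimization.

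We show that the obstruction present in the Dirichlet problem does not occur for any finite $\beta$.

\begin{theorem}\label{th:bounded}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain and let $\beta\in C^\infty(\partial\Omega)$, $\beta\ge0$, $\beta\not\equiv0$. Then \eqref{P} has a solution. If $\beta>\frac{n-2}2H$ at some point of $\partial\Omega$, it has infinitely many solutions with pairwise distinct energies.
\end{theorem}

The same question arises in exterior domains, where the Neumann condition is also admissible. For that condition Pan and Wang \cite{PW} studied least energy solutions, which exist when the obstacle has a point of negative mean curvature. L.~Wang \cite{LW} constructed infinitely many solutions outside convex obstacles with suitable symmetries, for $n\ge4$. We need no assumption on the obstacle.

\begin{theorem}\label{th:exterior}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth domain with bounded non-empty complement and let $\beta\in C^\infty(\partial\Omega)$, $\beta\ge0$. Then \eqref{P} has infinitely many solutions with $u=O(|x|^{2-n})$ at infinity and with pairwise distinct finite energies.
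\end{theorem}

Both statements are deduced from Theorem \ref{th:main}, which concerns compact manifolds with boundary.

Let $m$ be the energy of a bubble concentrating on the boundary. We produce Palais--Smale sequences at levels slightly above $km$, for large $k$. Since bubbling can only carry away multiples of $m$, their weak limits are non-trivial. The levels come from the competition between two effects. Where $\beta>\frac{n-2}2H$, the energy of a concentrated bubble is larger than $m$. Different bubbles attract each other, and this prevails when many of them are crowded on a curve.

The use of the attraction between bumps, together with barycenter constraints, to reach a level at which compactness can be recovered goes back to \cite{BC,BeCe,BL}. The scheme we follow is closest to that of X.~Zhang \cite{Z}, who treated the Schr\"odinger equation with a slowly decaying potential. She links peaks on circles with configurations obtained by successive splittings along binary trees, as in \cite{KV}, and distinguishes the levels modulo $m$, as in \cite{DS}. For the Neumann problem $-\Delta u+\lambda u=u^{p-1}$ in a bounded domain, which always has a constant solution, infinitely many solutions were recently obtained by related topological arguments: in \cite{YZ} for $n\ge7$, and in \cite{N} for $n\ge4$ and for $n=3$ when $H<0$ somewhere. Here the round circles are replaced by the fibres of a piecewise linear map defined on the boundary. Moreover, we superpose the bubbles in the $\ell^2$ sense. This gives upper bounds which are uniform in $k$ in a few lines, and no finite dimensional reduction is needed.

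Section \ref{setting} contains the general result. The energy of the test functions is estimated in Section \ref{estimates}, and Palais--Smale sequences are described in Section \ref{compactness}. The linking argument and the proofs of the theorems are in Section \ref{linking}.

\section{Setting and general result}\label{setting}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge3$, with non-empty boundary $\Sigma$. Given $h\in C^\infty(M)$ and $\beta\in C^\infty(\Sigma)$, we consider
\begin{equation}\label{PM}
\begin{cases}
-\Delta_g u+hu=u^{p-1},\quad u>0&\text{in }M,\\
\partial_\nu u+\beta u=0&\text{on }\Sigma.
\end{cases}
\end{equation}
We assume that
\begin{equation}\label{coercive}
\|u\|^2:=\int_M\big(|\nabla u|^2+hu^2\big)+\int_\Sigma\beta u^2\quad\text{is coercive on }H^1(M),
\end{equation}
and we use the corresponding scalar product $\langle\cdot,\cdot\rangle$. This condition is necessary for solvability, as is seen by testing \eqref{PM} with the first eigenfunction. The energy is the $C^2$ functional
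\[
I(u)=\frac12\|u\|^2-\frac1p\int_Mu_+^p,\qquad u_\pm=\max\{\pm u,0\}.
\]
Its non-zero critical points are smooth \cite{Ch} and positive, so they are the solutions of \eqref{PM}. We set
\[
W(x)=\frac{[n(n-2)]^{(n-2)/4}}{(1+|x|^2)^{(n-2)/2}},\qquad W_\eps(x)=\eps^{-(n-2)/2}W(x/\eps),
\]
\[
\mu=\int_{\R^n_+}|\nabla W|^2=\int_{\R^n_+}W^p,\qquad m=\frac\mu n.
\]

\begin{theorem}\label{th:main}
Assume \eqref{coercive}, and that $\beta>\frac{n-2}2H$ at some point of $\Sigma$. Then there are solutions $u_j$ of \eqref{PM} and integers $N_j$ such that
\[
0<I(u_j)-N_jm\to0\qquad\text{as }j\to\infty.
\]
In particular, \eqref{PM} has infinitely many solutions with pairwise distinct energies.
\end{theorem}

\begin{remark}
The strict inequality cannot be relaxed. In the unit ball with $h=0$ and $\beta=\frac{n-2}2$, the problem is conformally equivalent to the Neumann problem in a half-space. By reflection and the classification in \cite{CGS}, all its solutions have energy $m$.
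\end{remark}

\begin{remark}
For a Euclidean domain with $n=3$, $h=\lambda>0$ and $\beta=0$, Theorem \ref{th:main} reduces to the three-dimensional result of \cite{N}. It does not contain the results of \cite{N,YZ} on the Neumann problem in mean convex domains.
\end{remark}

The problem behaves well under conformal changes. Let $\phi>0$ be smooth, $\tilde g=\phi^{4/(n-2)}g$ and $u=\phi\tilde u$. Then $I(u)=\tilde I(\tilde u)$, where $\tilde I$ is the functional associated with $\tilde g$ and
\begin{equation}\label{conformal}
\tilde h=\phi^{1-p}(-\Delta_g\phi+h\phi),\qquad
\tilde\beta=\phi^{-n/(n-2)}(\partial_\nu\phi+\beta\phi).
\end{equation}
The function $\frac{n-2}2H$ transforms by the same rule as $\beta$, so the sign of $\beta-\frac{n-2}2H$ is preserved. Choosing $\phi$ with $\partial_\nu\phi+\frac{n-2}2H\phi=0$ on $\Sigma$, we may and do assume that
\begin{equation}\label{minimal}
H\equiv0\quad\text{on }\Sigma.
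\end{equation}
The hypothesis of Theorem \ref{th:main} then says that $\beta$ is positive somewhere.

We shall use three classical facts.

\smallskip
\noindent(A) The sharp Sobolev inequality \cite{T} gives, by reflection,
\[
\int_{\R^n_+}|\nabla f|^2\ge\mu^{2/n}\|f\|_{L^p(\R^n_+)}^2,\qquad f\in D^{1,2}(\R^n_+).
\]
If $f_j\in D^{1,2}(\R^n)$ are non-negative and both $\int|\nabla f_j|^2$ and $\int f_j^p$ tend to $2\mu$, then $f_j-W_{\eps_j}(\cdot-x_j)\to0$ in $D^{1,2}(\R^n)$ for suitable $\eps_j$ and $x_j$ \cite{L}.

\smallskip
\noindent(B) There is $\theta<1$ such that
\[
(p-1)\int_{\R^n}W^{p-2}\varphi^2\le\theta\int_{\R^n}|\nabla\varphi|^2
\]
whenever $\varphi$ is orthogonal in $D^{1,2}(\R^n)$ to $W$, $\partial_\eps W_\eps|_{\eps=1}$ and $\partial_1W,\dots,\partial_nW$ \cite{BE}.

\smallskip
\noindent(C) Let $B\subset\R^n$ be a ball and let $f_j\in H^1_0(B)$ satisfy $f_j\ge0$, $f_j\rightharpoonup0$ and $\Delta f_j+f_j^{p-1}\to0$ in $H^{-1}(B)$. Then every limit point of $\int f_j^p$ is an integer multiple of $2\mu$. This is Struwe's global compactness theorem \cite{S} for non-negative sequences; see also \cite{BC}.

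\section{Asymptotic estimates}\label{estimates}

For $a\in\Sigma$ we use Fermi coordinates $x=(x',x_n)$ centered at $a$. Thus $x_n$ is the distance from $\Sigma$, and $x'$ are the normal coordinates in $\Sigma$ of the nearest boundary point. They are defined for $|x|<2\rho_0$, where $\rho_0\in(0,1)$ does not depend on $a$. We write $|x|_a$ for $|x|$, put $B_s^+(a)=\{|x|_a<s\}$, and denote by $d_\Sigma$ the distance in $\Sigma$. By \eqref{minimal}, uniformly in $a$,
\begin{equation}\label{fermi}
g^{\alpha n}=0,\quad g^{nn}=1,\quad g^{\alpha\gamma}=\delta_{\alpha\gamma}+2\pi_{\alpha\gamma}x_n+O(|x|^2),\quad\sqrt{\det g}=1+O(|x|^2)
\end{equation}
for $\alpha,\gamma<n$, where the second fundamental form $(\pi_{\alpha\gamma})$ at $a$ is trace-free.

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<\rho\le\rho_0$ let
\[
U^\rho_{a,\eps}=\zeta(|x|_a/\rho)\,W_\eps(x).
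\]
All errors will be compared with the quantity
\[
e(\eps)=\int_{|x'|<1}W_\eps(x',0)^2\,dx'\asymp
\begin{cases}\eps|\log\eps|&\text{if }n=3,\\ \eps&\text{if }n\ge4.\end{cases}
\]
The following expansions are of a standard type, cf.\ \cite{W,E}.

\begin{lemma}\label{le:one}
Fix $\rho$ and let $U=U^\rho_{a,\eps}$. As $\eps\to0$, uniformly in $a\in\Sigma$,
\[
\|U\|^2=\mu+\beta(a)e(\eps)+o(e(\eps)),\qquad
\int_MU^p=\mu+o(e(\eps)),\qquad
\|I'(U)\|^2=o(e(\eps)).
\]
\end{lemma}

\begin{proof}
Put
\[
\kappa=\eps^{n-2}+\int_{|x|<1}\big(W_\eps^2+|x|^2|\nabla W_\eps|^2+|x|^2W_\eps^p\big)dx+\int_{|x'|<1}|x'|W_\eps(x',0)^2dx'.
\]
Then $\kappa=O(\eps)$ for $n=3$ and $\kappa=O(\eps^2|\log\eps|)$ for $n\ge4$, so that $\kappa=o(e(\eps))$. Since $U$ is radial in $x$ and $\pi$ is trace-free, the integral of $x_n\pi_{\alpha\gamma}\partial_\alpha U\partial_\gamma U$ over $\R^n_+$ vanishes. By \eqref{fermi}, the first two formulas hold with remainders $O(\kappa)$.

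Given $\varphi\in H^1(M)$, subtract from $I'(U)\varphi$ the identity
\[
\int_{\R^n_+}\nabla W_\eps\cdot\nabla\big(\zeta(|x|/\rho)\varphi\big)\,dx-\int_{\R^n_+}W_\eps^{p-1}\zeta(|x|/\rho)\varphi\,dx=0.
\]
The Sobolev and trace inequalities then give
\[
\|I'(U)\|\le C\Big(\kappa^{1/2}+\big\||x|W_\eps^{p-1}\big\|_{L^{p/(p-1)}(\R^n)}+\|W_\eps(\cdot,0)\|_{L^{2(n-1)/n}(|x'|<1)}\Big).
\]
The second term is $O(\eps)$. The third is $O(\eps^{1/2})$ for $n=3$ and $O(\eps|\log\eps|^{2/3})$ for $n\ge4$. The squares of all three are $o(e(\eps))$.
\end{proof}

For $a=(a_1,\dots,a_k)\in\Sigma^k$ and $t\in T:=[1/2,3/2]^k$ we define
\[
\Gamma_\eps(a,t)=\Big(\sum_{i=1}^kt_i^2\big(U^{\rho_0}_{a_i,\eps}\big)^2\Big)^{1/2}.
\]
Writing $U_i=U^{\rho_0}_{a_i,\eps}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{convex}
|\nabla\Gamma_\eps(a,t)|^2\le\sum_it_i^2|\nabla U_i|^2\quad\text{a.e.}
\end{equation}
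The map $(\eps,a,t)\mapsto\Gamma_\eps(a,t)\in H^1(M)$ is continuous by dominated convergence. Indeed, at an interior point where all the $U_i$ vanish so do their gradients, and \eqref{convex} applies.

Let $\psi(s)=\mu(s^2/2-s^p/p)$. On $[0,\infty)$ this function has the strict maximum $\psi(1)=m$.

\begin{lemma}\label{le:many}
There are $C_0,c_0,\eps_0>0$, independent of $k$, with the following property. Let $L\ge1$ and $L\eps\le\eps_0$. Suppose that there are $N\ge0$ disjoint pairs of indices $\{i,i'\}$ with $d_\Sigma(a_i,a_{i'})\le L\eps$. Then, for all $t\in T$,
\[
I(\Gamma_\eps(a,t))\le\sum_{i=1}^k\psi(t_i)+C_0k\,e(\eps)-c_0NL^{-2(n-2)}.
\]
\end{lemma}

\begin{proof}
By \eqref{convex} and the definition of $\Gamma_\eps$, we have $\|\Gamma_\eps\|^2\le\sum_i\|t_iU_i\|^2$, whatever the signs of $h$ and $\beta$. Put $s=p/2>1$ and $f_i=t_i^2U_i^2$. The function $\tau\mapsto\tau^s$ is superadditive, and
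\[
(\tau+\tau')^s-\tau^s-\tau'^s\ge(s-1)\tau^{s-1}\tau'\qquad\text{for }\tau\ge\tau'\ge0.
\]
Therefore, summing over the given pairs,
\[
\Gamma_\eps^p\ge\sum_if_i^s+(s-1)\sum_{\{i,i'\}}\max\{f_i,f_{i'}\}^{s-1}\min\{f_i,f_{i'}\}.
\]
On $B_\eps^+(a_i)$ we have $|x|_{a_{i'}}\le2L\eps$. If $\eps_0\le\rho_0/4$, it follows that $f_i\ge c\eps^{2-n}$ and $f_{i'}\ge c\eps^{2-n}L^{-2(n-2)}$ there. Thus each pair contributes at least $cL^{-2(n-2)}$ to $\int\Gamma_\eps^p$. Finally, $I(t_iU_i)\le\psi(t_i)+C_0e(\eps)$ by Lemma \ref{le:one}.
\end{proof}

We next sweep out the boundary by curves of bounded length.

\begin{lemma}\label{le:sweep}
Suppose that $\beta$ is positive somewhere. There are a continuous map $F:\Sigma\to\R^{n-2}$, a constant $\Lambda\ge1$ and a smooth chart $z=(z_1,\dots,z_{n-1})$ of $\Sigma$, whose image contains the closed unit ball, such that:
\begin{itemize}
\item[i)] on $O=\{|z|<1\}$ one has $F=(z_2,\dots,z_{n-1})$ and $\inf_O\beta>0$;
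\item[ii)] for $0<s\le1$, every fibre of $F$ is covered by at most $\Lambda/s$ sets of $d_\Sigma$-diameter at most $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a smooth triangulation of $\Sigma$ \cite{Wh}. Send its vertices to points of $\R^{n-2}$ in general position, and extend affinely to the simplices. On each $(n-1)$-simplex the resulting map has rank $n-2$. Hence a fibre meets each such simplex in at most one segment, and the lengths of these segments in $\Sigma$ are uniformly bounded. This gives ii).

Choose a point with $\beta>0$ in the interior of an $(n-1)$-simplex. After a translation and a dilation of $\R^{n-2}$, suitable affine coordinates centered at this point satisfy i).
\end{proof}

Let us set
\[
\sigma=\frac1{4(n-2)},\qquad\eps_k=k^{-1-\sigma},\qquad\omega_k=C_0k\sup_{0<\eps\le\eps_k}e(\eps).
\]
Notice that $\omega_k=O(k^{-\sigma}\log k)$ tends to zero.

\begin{proposition}\label{pr:upper}
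Let $k$ be sufficiently large and $0<\eps\le\eps_k$. Then
\begin{equation}\label{upper}
I(\Gamma_\eps(a,t))\le km+C_0k\,e(\eps)\le km+\omega_k\qquad\text{on }\Sigma^k\times T.
\end{equation}
Moreover, $I(\Gamma_\eps(a,t))<km$ in each of the following cases:
\begin{itemize}
\item[i)] $t\in\partial T$;
\item[ii)] $a_i=a_{i'}$ for some $i\ne i'$;
\item[iii)] $\eps=\eps_k$ and $F(a_1)=\dots=F(a_k)$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma \ref{le:many} with $N=0$ gives \eqref{upper}. It also gives i), as soon as $\omega_k<m-\max\{\psi(1/2),\psi(3/2)\}$. For ii) we take $N=L=1$ and require $\omega_k<c_0$.

In case iii), Lemma \ref{le:sweep} distributes the points among at most $k/2$ sets of diameter at most $2\Lambda/k$. Forming pairs within each set leaves at most $k/2$ points unpaired. Hence Lemma \ref{le:many} applies with $N\ge k/4$ and $L=2\Lambda k^\sigma$, and we obtain
\[
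I(\Gamma_{\eps_k}(a,t))\le km+\omega_k-c\,k^{1-2\sigma(n-2)}=km+\omega_k-c\sqrt k<km.\qedhere
\]
\end{proof}

\section{Loss of compactness}\label{compactness}

We only need to know how much energy a Palais--Smale sequence can lose. This is well known, and we recall how it reduces to (C).

\begin{lemma}\label{le:split}
Assume \eqref{coercive}. If $I(u_j)\to c$ and $I'(u_j)\to0$, then
\[
c=I(u_0)+Nm,
\]
where $N\ge0$ is an integer and $u_0$ is either zero or a solution of \eqref{PM}.
\end{lemma}

\begin{proof}
The sequence is bounded, because $\|u_j\|^2=nI(u_j)-\frac npI'(u_j)u_j$. Testing with $(u_j)_-$ shows that $(u_j)_-\to0$, so we may assume $u_j\ge0$. Along a subsequence, $u_j$ converges weakly and a.e.\ to a critical point $u_0\ge0$. Put $w_j=u_j-u_0$. By the Brezis--Lieb lemma \cite{BrL} and the compactness of the lower order terms,
\[
c=I(u_0)+\frac1n\lim_j\int_M|w_j|^p
\]
and
\begin{equation}\label{wj}
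\int_M\nabla w_j\cdot\nabla\varphi-\int_M|w_j|^{p-2}w_j\varphi=o(1)\|\varphi\|,
\end{equation}
uniformly in $\varphi\in H^1(M)$. Since $(w_j)_-\le u_0$, the negative parts tend to zero in $L^p$, and then in $H^1$ by \eqref{wj}. So we may also assume $w_j\ge0$.

Testing \eqref{wj} with smooth multiples of $w_j$ shows that the measures $|\nabla w_j|^2dv_g$ and $w_j^pdv_g$ have the same weak limit, along a subsequence. By the concentration--compactness lemma \cite{L}, this limit is a finite sum $\sum_l\nu_l\delta_{x_l}$.

Multiply $w_j$ by a cut-off function which equals $1$ near $x_l$ and vanishes near the other atoms. Use normal coordinates at $x_l$ if this is an interior point. If $x_l\in\Sigma$, use Fermi coordinates and extend evenly across $\{x_n=0\}$. The resulting sequence concentrates at the origin, where the metric is Euclidean, so by \eqref{wj} it satisfies the hypotheses of (C). It follows that $\nu_l$ is a multiple of $2\mu$ in the first case and of $\mu$ in the second.
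\end{proof}

\section{The linking argument and proofs of the main results}\label{linking}

Until the proof of Theorem \ref{th:main} we assume its hypotheses, together with \eqref{minimal}. We fix $k=2^\ell$ so large that Proposition \ref{pr:upper} holds. Constants may now depend on $k$. Points of $O$ are identified with their coordinates $z$.

We first describe the positions of the bubbles in the second linking set, using the construction by binary trees mentioned in the Introduction. Label the $k$ indices by the words $i=(i_1,\dots,i_\ell)\in\{-1,1\}^\ell$. Attach a unit vector $\xi_w\in S^{n-2}\subset\R^{n-1}$ to each of the $k-1$ words $w$ of length $|w|<\ell$, the empty word included, and set
\[
y_i(\xi)=\sum_{s=1}^\ell4^{-s}\,i_s\,\xi_{(i_1,\dots,i_{s-1})}.
\]
Let $Y\subset O^k$ be the set of all the configurations $y(\xi)$. Let $G$ be the group of permutations of the indices generated by the exchanges of the two subtrees below a word $w$. It is the automorphism group of the binary tree, and its order is $2^{k-1}$.

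For $f=(f_i)\in(\R^{n-2})^k$ we denote by $[f]$ its class in the quotient $V$ of $(\R^{n-2})^k$ by the diagonal. Thus $\dim V=(k-1)(n-2)$.

\begin{lemma}\label{le:tree}
The set $Y$ is a compact manifold of dimension $(k-1)(n-2)$, and the points of each $y\in Y$ are distinct. The group $G$ acts freely on $Y$. The zeros of the map $y\mapsto[(F(y_i))_i]$ from $Y$ to $V$ are non-degenerate and form exactly one $G$-orbit.
\end{lemma}

\begin{proof}
If $i$ and $i'$ first differ in position $s$, then
\[
|y_i-y_{i'}|\ge2\Big(4^{-s}-\sum_{s'>s}4^{-s'}\Big)>0.
\]
Exchanging the subtrees below $w$ amounts to changing the sign of $\xi_w$ and exchanging the vectors attached to the two subtrees. So $G$ preserves $Y$, and it acts freely since the points are distinct.

For a family $(f_i)$, let $\bar f_w$ be the mean of the $f_i$ over the indices beginning with $w$. Then
\[
\bar y_{(w,1)}-\bar y_{(w,-1)}=2\cdot4^{-|w|-1}\xi_w,
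\]
so $\xi\mapsto y(\xi)$ is an embedding. The differences $\bar f_{(w,1)}-\bar f_{(w,-1)}$ are linear coordinates on $V$. In these coordinates, and up to positive factors, our map sends each $\xi_w$ to its last $n-2$ components. Its zeros are the $2^{k-1}$ points at which every $\xi_w$ equals $(\pm1,0,\dots,0)$. They are non-degenerate, and they form one orbit because $|G|=2^{k-1}$.
\end{proof}

Choose $r\in(0,\rho_0/4)$ such that, for every $y\in Y$, the half-balls $B^+_{4r}(y_i)$ are pairwise disjoint and meet $\Sigma$ inside $O$. Extend $z$ to them so that it does not depend on $x_n$. Let $\chi_{y_i}=\zeta(|x|_{y_i}/4r)$, which equals $1$ on $B^+_{2r}(y_i)$. For $u\in H^1(M)$ and $y\in Y$ we define the continuous functionals
\[
A_i(u,y)=\int_M\chi_{y_i}u_+^p-\mu,\qquad
b_i(u,y)=\int_M\chi_{y_i}\big(z-z(y_i)\big)u_+^p\in\R^{n-1},
\]
\[
D(u,y)=\int_M\dist\big(\cdot,\{y_1,\dots,y_k\}\big)\,u_+^p.
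\]
The second linking set prescribes the local masses and barycenters:
\[
\mathcal S=\big\{(u,y)\in H^1(M)\times Y:\ A_i(u,y)=0,\ b_i(u,y)=0\ \text{ for all }i\big\}.
\]
Observe that $D>0$ on $\mathcal S$. The positivity of $\beta$ enters in the next estimate.

\begin{proposition}\label{pr:lower}
There are $\delta,c_1>0$ such that
\[
I(u)\ge km+c_1D(u,y)^2\qquad\text{for all }(u,y)\in\mathcal S\text{ with }D(u,y)\le\delta.
\]
\end{proposition}

\begin{proof}
Otherwise there are $(u_j,y^j)\in\mathcal S$ such that $D_j:=D(u_j,y^j)\to0$ and
\begin{equation}\label{absurd}
I(u_j)<km+D_j^2/j.
\end{equation}
We pass to subsequences whenever necessary, and assume that $y^j\to y\in Y$.

\emph{Step 1: $u_j$ is close to a sum of bubbles.}
The conditions $A_i=0$ and $D_j\to0$ give
\[
(u_j)_+^p\,dv_g\rightharpoonup\mu\sum_i\delta_{y_i}.
\]
By \eqref{absurd} we then have
\[
\|(u_j)_+\|^2+\|(u_j)_-\|^2=\|u_j\|^2\le k\mu+o(1).
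\]
In particular $(u_j)_+\rightharpoonup0$, so that $\|(u_j)_+\|^2=\int|\nabla(u_j)_+|^2+o(1)$. For small $s>0$, the inequality in (A), applied to $\zeta(|x|_{y_i}/s)(u_j)_+$, yields
\[
\liminf_j\int_{B_s^+(y_i)}|\nabla(u_j)_+|^2\ge(1-Cs)\mu.
\]
Hence $(u_j)_-\to0$ in $H^1(M)$ and $|\nabla(u_j)_+|^2dv_g\rightharpoonup\mu\sum_i\delta_{y_i}$.

Write $\chi_{y_i}(u_j)_+$ in Fermi coordinates at $y_i$ and extend it evenly. By (A), it is at distance $o(1)$ in $D^{1,2}(\R^n)$ from a function $W_\eps(\cdot-\bar x)$, and $\eps\to0$, $\bar x\to0$ because of the concentration. Evenness forces $\bar x_n/\eps\to0$, so we may take $\bar x_n=0$. We conclude that there are $a_i^0\in\Sigma$ and $\eps_i^0>0$, depending on $j$, such that
\[
a_i^0\to y_i,\qquad\eps_i^0\to0,\qquad\Big\|u_j-\sum_iU^r_{a_i^0,\eps_i^0}\Big\|\to0.
\]

Now minimize $\|u_j-\sum_i\alpha_iU^r_{a_i,\eps_i}\|$ over the compact set
\[
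|\alpha_i-1|\le1/2,\qquad\eps_i^0/2\le\eps_i\le2\eps_i^0,\qquad d_\Sigma(a_i,a_i^0)\le\eps_i^0.
\]
The minimum tends to zero. Rescaling around each $a_i^0$, we see that the minimizing parameters satisfy $\alpha_i\to1$, $\eps_i/\eps_i^0\to1$ and $d_\Sigma(a_i,a_i^0)/\eps_i^0\to0$. They are therefore interior for large $j$. Omitting $j$ from the parameters and writing $U_i=U^r_{a_i,\eps_i}$, we have obtained
\begin{equation}\label{decomp}
u_j=\sum_i\alpha_iU_i+v,\qquad\|v\|\to0,\qquad v\perp U_i,\ \partial_{\eps_i}U_i,\ \partial_{a_i}U_i.
\end{equation}
Each $U_i$ is supported in $B^+_{2r}(y^j_i)$.

\emph{Step 2: the quadratic term.}
Let $q_i=\int_MU_i^{p-2}v^2$. We claim that
\begin{equation}\label{gap}
(p-1)\sum_iq_i\le(\theta+o(1))\|v\|^2.
\end{equation}
We may assume $v\ne0$. Let $\hat v_j=v/\|v\|\rightharpoonup\hat v$. Then
\[
1=\|\hat v\|^2+\int_M|\nabla(\hat v_j-\hat v)|^2+o(1).
\]
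In Fermi coordinates at $a_i$, the functions $\eps_i^{(n-2)/2}\hat v_j(\eps_ix)$, cut off at distance $2r/\eps_i$, converge weakly in $D^{1,2}(\R^n_+)$ to some $\varphi_i$. The same rescalings of the fixed function $\hat v$ tend weakly to zero. Consequently
\[
\sum_i\int_{\R^n_+}|\nabla\varphi_i|^2\le1,\qquad\frac{q_i}{\|v\|^2}\to\int_{\R^n_+}W^{p-2}\varphi_i^2.
\]
The functions $U_i$, $\eps_i\partial_{\eps_i}U_i$ and $\eps_i\partial_{a_i}U_i$ tend to zero in $L^2(M)$ and in $L^2(\Sigma)$. After rescaling they converge strongly in $D^{1,2}(\R^n_+)$ to $W$, $\partial_\eps W_\eps|_{\eps=1}$ and $-\partial_\alpha W$, $\alpha<n$. By \eqref{decomp}, the even extension of $\varphi_i$ is orthogonal to these functions. It is orthogonal to $\partial_nW$ by parity. So \eqref{gap} follows from (B).

\emph{Step 3: expansion of the energy.}
Put $R=\sum_ie(\eps_i)+\|v\|^2$. By Lemma \ref{le:one} and \eqref{decomp},
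\[
\int_MU_i^{p-1}v=\langle U_i,v\rangle-I'(U_i)v=o(R).
\]
We expand the constraint $A_i=0$ to second order in $v$. The remainder is $O(\|v\|^{\min\{3,p\}})$, so Lemma \ref{le:one} gives
\[
\mu=\int_M\chi_{y_i^j}(\alpha_iU_i+v)_+^p=\alpha_i^p\mu+\frac{p(p-1)}2\,q_i+o(R).
\]
Hence
\begin{equation}\label{alpha}
\alpha_i^2\mu=\mu-(p-1)q_i+o(R).
\end{equation}
The $U_i$ have disjoint supports and are orthogonal to $v$. Using Lemma \ref{le:one} once more, we find
\[
\|u_j\|^2=\sum_i\alpha_i^2\|U_i\|^2+\|v\|^2=k\mu+\sum_i\beta(a_i)e(\eps_i)+\|v\|^2-(p-1)\sum_iq_i+o(R).
\]
On the other hand,
\[
\int_M(u_j)_+^p=k\mu+\int_M\Big(1-\sum_i\chi_{y_i^j}\Big)v_+^p=k\mu+o(R).
\]
Since $\inf_O\beta>0$, these formulas and \eqref{gap} show that, for some $c>0$ and all large $j$,
\begin{equation}\label{R}
I(u_j)\ge km+cR.
\end{equation}

Finally, by \eqref{decomp} and \eqref{alpha},
\[
\Big\|(u_j)_+^p-\sum_iU_i^p\Big\|_{L^1(M)}\le CR^{1/2},\qquad\int_M|x|_{a_i}U_i^p\le C\eps_i\le CR^{1/2}.
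\]
The constraint $b_i=0$ then gives $|z(a_i)-z(y_i^j)|\le CR^{1/2}$, and so $D_j\le CR^{1/2}$. Together with \eqref{R}, this contradicts \eqref{absurd}.
\end{proof}

We shall use the degree modulo $2$ in the following standard form. Consider a continuous section of a real vector bundle whose rank equals the dimension of the base manifold, and suppose that its zero set is compact. Its degree is the parity of the number of zeros of a transverse approximation. The degree satisfies excision. It is invariant under homotopies, defined on an open subset of the product of an interval with the base, whose total zero set is compact.

\begin{proposition}\label{pr:link}
The functional $I$ has a Palais--Smale sequence at some level in $(km,km+\omega_k]$.
\end{proposition}

\begin{proof}
Suppose that it does not, and let $\gamma=\frac14\min\{c_1\delta^2,\omega_k\}$. Then $\|I'\|$ is bounded away from zero on the set $\{km+\gamma\le I\le km+\omega_k\}$. Following a truncated negative gradient flow for a fixed time, we obtain a continuous map $\eta:\{I\le km+\omega_k\}\to H^1(M)$ such that
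\begin{equation}\label{eta}
I(\eta(u))\le\min\{I(u),\,km+2\gamma\},\qquad\eta(u)=u\quad\text{if }I(u)\le km+\gamma.
\end{equation}

Consider the manifold
\[
X=\big\{(a,t,y)\in\Sigma^k\times\operatorname{int}T\times Y:\ a_i\ne a_{i'}\text{ for }i\ne i'\big\}.
\]
The symmetric group $\mathfrak S_k$ permutes the pairs $(a_i,t_i)$, the group $G$ acts on $y$, and the resulting action of $\mathfrak S_k\times G$ on $X$ is free. For $0<\eps\le\eps_k$ we write $u=\eta(\Gamma_\eps(a,t))$, which is well defined by \eqref{upper}, and set
\[
\Psi_\eps(a,t,y)=\Big([(F(a_i))_i],\ \big(b_i(u,y),A_i(u,y)\big)_i\Big)\in V\times(\R^{n-1}\times\R)^k.
\]
The target has the same dimension as $X$, namely $(k-1)(n-2)+kn$. The map is equivariant if $\mathfrak S_k$ acts on $V$ and $G$ on $(\R^{n-1}\times\R)^k$ by permutations. It therefore defines a section of a vector bundle over $X/(\mathfrak S_k\times G)$. We restrict this section to the quotient of the invariant open set
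\[
X_\eps=\{(a,t,y)\in X:\ D(u,y)<\delta\}.
\]

\emph{Step 1: the degree is zero for every $\eps$.}
Fix $\eps_*\in(0,\eps_k)$. We check that the set of all $(\eps,a,t,y)$ with
\[
\eps_*\le\eps\le\eps_k,\qquad(a,t,y)\in X_\eps,\qquad\Psi_\eps(a,t,y)=0
\]
is compact. Take a limit point of this set in $[\eps_*,\eps_k]\times\Sigma^k\times T\times Y$. At this point $(u,y)\in\mathcal S$ and $D(u,y)\le\delta$. By Proposition \ref{pr:lower} and \eqref{eta},
\begin{equation}\label{chain}
km<km+c_1D(u,y)^2\le I(u)\le\min\{I(\Gamma_\eps(a,t)),\,km+2\gamma\}.
\end{equation}
The choice of $\gamma$ gives $D(u,y)<\delta$. Cases i) and ii) of Proposition \ref{pr:upper} show that $t\in\operatorname{int}T$ and that the $a_i$ are distinct. This proves compactness. By \eqref{chain} and case iii) of the same proposition, there are no zeros for $\eps=\eps_k$. Hence $\Psi_{\eps_*}$ has degree zero on the quotient of $X_{\eps_*}$.

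\emph{Step 2: the degree is one for small $\eps$.}
If $\eps$ is small, \eqref{upper} and \eqref{eta} show that $u=\Gamma_\eps(a,t)$ on all of $\Sigma^k\times T$. Let $r_1\in(0,r)$, and let $X'$ be the set of $(a,t,y)\in X$ such that, after a permutation of the $a_i$, one has $d_\Sigma(a_i,y_i)<r_1$ for all $i$. This set is open and invariant. On its closure $D(u,y)\le C(r_1+\eps)$. We fix $r_1$ so small that $X'\subset X_\eps$ for all small $\eps$.

For small $\eps$, all the zeros of $\Psi_\eps$ in $X_\eps$ belong to $X'$. Indeed, take a sequence of such zeros with $\eps\to0$, along which $a$ and $y$ converge to some $\bar a$ and $\bar y$. By \eqref{chain} and \eqref{upper} we have $D(u,y)\to0$, and so $u^pdv_g\rightharpoonup\mu\sum_i\delta_{\bar y_i}$. But $u^p\to0$ in $L^1$ away from the points $\bar a_i$. Since the $k$ points $\bar y_i$ are distinct, $\bar a$ is a permutation of $\bar y$, which proves the assertion.

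On the closure of $X'$ the points $a_i$ stay apart, so $u^pdv_g$ converges to $\mu\sum_it_i^p\delta_{a_i}$ as $\eps\to0$. It follows that $\Psi_\eps$ converges uniformly there to an equivariant map $\Psi_0$. On the part where $d_\Sigma(a_i,y_i)\le r_1$ for all $i$, it is given by
\[
\Psi_0(a,t,y)=\Big([(F(a_i))_i],\ \big(\mu t_i^p(z(a_i)-z(y_i)),\ \mu(t_i^p-1)\big)_i\Big).
\]
Thus $\Psi_0$ vanishes exactly when all the $t_i$ equal $1$, $a$ is a permutation of $y$, and $F(y_1)=\dots=F(y_k)$. In particular it has no zeros on the boundary of $X'$. By Lemma \ref{le:tree}, its zeros are non-degenerate and form a single orbit of $\mathfrak S_k\times G$. So $\Psi_0$ has degree one on the quotient of $X'$. By linear homotopy and excision, $\Psi_\eps$ has degree one on the quotient of $X_\eps$ for small $\eps$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $k=2^\ell$ be large, so that in particular $\omega_k<m$. By Proposition \ref{pr:link} and Lemma \ref{le:split}, there are a critical point $u$ of $I$ and an integer $N$ such that
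\[
0<I(u)-(k-N)m\le\omega_k.
\]
Then $I(u)$ is not a multiple of $m$. So $u\ne0$, and $u$ solves \eqref{PM}. Since $\omega_k\to0$, letting $\ell\to\infty$ gives the required sequence. The residues of its energies modulo $m$ are positive and tend to zero, so they take infinitely many values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
We take $M=\overline\Omega$ and $h=0$. Condition \eqref{coercive} holds because $\beta\ge0$ and $\beta\not\equiv0$. If $\beta>\frac{n-2}2H$ somewhere, Theorem \ref{th:main} applies.

The two remaining cases are known. Suppose that $\beta<\frac{n-2}2H$ at a point $a$. After the normalization \eqref{minimal} we have $\beta(a)<0$, and Lemma \ref{le:one} gives, for $U=U^{\rho_0}_{a,\eps}$ with $\eps$ small,
\[
\max_{s\ge0}I(sU)=\frac1n\Big(\frac{\|U\|^2}{\|U\|_{L^p}^2}\Big)^{n/2}<m.
\]
The mountain pass theorem provides a Palais--Smale sequence at a level in $(0,m)$, and Lemma \ref{le:split} yields a solution, as in \cite{W}.

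Suppose finally that $\beta\equiv\frac{n-2}2H$. By \cite{E}, a compact manifold which has a non-umbilic boundary point, or which is locally conformally flat with umbilic boundary, carries a conformal metric of constant scalar curvature with minimal boundary. One of these alternatives holds for $\overline\Omega$. The scalar curvature is positive by \eqref{coercive}, so a multiple of the conformal factor solves \eqref{P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exterior}]
Let $\phi=(2/(1+|x|^2))^{(n-2)/2}$. With the metric $\phi^{4/(n-2)}dx^2$, the set $M=\overline\Omega\cup\{\infty\}$ is a smooth compact domain of the round sphere. By \eqref{conformal}, the substitution $u=\phi\tilde u$ transforms \eqref{P} into \eqref{PM}, with $\tilde h=n(n-2)/4$ and a smooth coefficient $\tilde\beta$.

If $\tilde u$ is smooth and vanishes near $\infty$, the Sobolev inequality in the exterior domain gives
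\[
\|\tilde u\|^2=\int_\Omega|\nabla u|^2+\int_{\partial\Omega}\beta u^2\ge c\|u\|_{L^p(\Omega)}^2=c\|\tilde u\|^2_{L^p(M)}.
\]
Such functions are dense in $H^1(M)$, so $\|\tilde u\|^2\ge c\|\tilde u\|_{L^2(M)}^2$ on the whole space. Together with G\aa rding's inequality, this proves \eqref{coercive}.

At a point of $\partial\Omega$ farthest from the origin, the mean curvature with respect to the outward normal of $\Omega$ is negative. Hence $\beta-\frac{n-2}2H>0$ there, and this sign is conformally invariant. Theorem \ref{th:main} gives infinitely many solutions $\tilde u$ with distinct energies. They are smooth on $M$, so $u=\phi\tilde u=O(|x|^{2-n})$.
\end{proof}

\begin{remark}
In the unit ball with constant $\beta\ge n-2$, all the solutions given by Theorem \ref{th:bounded} are non-radial. Indeed, a radial solution is the restriction of some $W_\eps$, for which $-\partial_\nu W_\eps/W_\eps=(n-2)/(1+\eps^2)<n-2$.

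Our argument determines the energies only modulo $m$, because the Palais--Smale sequences of Proposition \ref{pr:link} may lose some bubbles. We expect that, under the hypotheses of Theorem \ref{th:main}, there are solutions of arbitrarily large energy, but we have not proved this.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} Adimurthi, G. Mancini, \emph{The Neumann problem for elliptic equations with critical nonlinearity}, in: Nonlinear Analysis, Scuola Norm. Sup., Pisa, 1991, 9--25.

\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.

\bibitem{BL} A. Bahri, P.-L. Lions, \emph{On the existence of a positive solution of semilinear elliptic equations in unbounded domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 365--413.

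\bibitem{BeCe} V. Benci, G. Cerami, \emph{Positive solutions of some nonlinear elliptic problems in exterior domains}, Arch. Rational Mech. Anal. 99 (1987), 283--300.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BrL} H. Brezis, E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{CGL} M. Chen, M. Grossi, Q. Li, \emph{Asymptotic behavior of solutions to elliptic problems with Robin boundary conditions}, arXiv:2604.10139.

\bibitem{Ch} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. 57 (1984), 154--206.

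\bibitem{DS} G. Devillanova, S. Solimini, \emph{Min-max solutions to some scalar field equations}, Adv. Nonlinear Stud. 12 (2012), 173--186.

\bibitem{E} J. F. Escobar, \emph{The Yamabe problem on manifolds with boundary}, J. Differential Geom. 35 (1992), 21--84.

\bibitem{N} \emph{Infinitely many positive solutions to the critical Neumann problem by minimax principle}, preprint, arXiv:2612.40187.

\bibitem{KV} R. Karasev, A. Volovikov, \emph{Waist of the sphere for maps to manifolds}, Topology Appl. 160 (2013), 1592--1602.

\bibitem{LX} J. Li, T. Xu, \emph{Radial uniqueness and nondegeneracy for the Robin Lane--Emden equation}, arXiv:2610.27984.

\bibitem{LZ} Y. Y. Li, M. Zhu, \emph{Sharp Sobolev inequalities involving boundary terms}, Geom. Funct. Anal. 8 (1998), 59--87.

\bibitem{L} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoamericana 1 (1985), 145--201.

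\bibitem{PW} X.-B. Pan, X. Wang, \emph{Semilinear Neumann problem in exterior domains}, Nonlinear Anal. 31 (1998), 791--821.

\bibitem{S} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984), 511--517.

\bibitem{T} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.

\bibitem{LW} L. Wang, \emph{Infinitely many solutions for an elliptic problem with critical exponent in exterior domain}, J. Partial Differ. Equ. 23 (2010), 80--104.

\bibitem{W} X.-J. Wang, \emph{Neumann problems of semilinear elliptic equations involving critical Sobolev exponents}, J. Differential Equations 93 (1991), 283--310.

\bibitem{Wh} J. H. C. Whitehead, \emph{On $C^1$-complexes}, Ann. of Math. 41 (1940), 809--824.

\bibitem{YZ} H. Yang, Xu Zhang, \emph{On the critical Lin--Ni conjecture}, arXiv:2612.29019.

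\bibitem{Z} Xinyue Zhang, \emph{Infinitely many positive solutions of a nonlinear Schr\"odinger equation without symmetry}, arXiv:2612.31024.

\end{thebibliography}

\end{document}
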